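\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\meas}{meas}

\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjV}{Vojta's conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\title[Forms in polynomially many variables]{The Hardy--Littlewood formula in polynomially many variables, assuming Vojta's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a general nonsingular form of degree $d$, Birch's circle method needs exponentially many variables in $d$. We show that, for several of its main applications, Vojta's conjecture brings this number down to $n_0=d(d+1)^3/2$. Assuming that conjecture, every nonsingular form in at least $n_0$ variables satisfies the Hardy--Littlewood formula in mean square, represents almost all integers that it represents locally, and takes the predicted number of prime values. Moreover, the Hasse principle and Manin's asymptotic hold for every smooth hypersurface $F(x)+G(y)=0$ with at least $n_0$ variables in each summand. These results follow from an extension of Vinogradov's mean value theorem to arbitrary nonsingular forms. We prove the linearization of this mean value estimate unconditionally, by a determinant method modulo one whose losses are polynomial in the degree. Vojta's conjecture is used once, to undo the linearization.
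\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{}
Let $X\subseteq\PP^{n-1}_\QQ$ be an integral hypersurface of degree $d\geq2$, and let $N(X,B)$ count its rational points of height at most $B$. The dimension growth conjecture of Heath-Brown and Serre, proved by Salberger \cite{Sal}, gives $N(X,B)\ll B^{n-2+\varepsilon}$. For $d\geq5$, Castryck, Cluckers, Dittmann and Nguyen \cite{CCDN} removed the $\varepsilon$ and made the constant polynomial in $d$.

For smooth $X$ in many variables one expects much more, namely $N(X,B)\sim cB^{n-d}$. Here the dependence on the degree is poorly understood. Birch \cite{Birch} proved the asymptotic for $n>(d-1)2^d$, and there are refinements in \cite{BP,DW}. Problems in which the values of a form are averaged need about half as many variables; see Destagnol and Sofos \cite{DS} on prime values. To our knowledge, all published thresholds for general nonsingular forms over $\QQ$ are exponential in $d$. Polynomial thresholds are known for diagonal forms \cite{Woo12,BDG,Woo19} and, by geometric methods, over function fields \cite{HL}.

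We show that Vojta's conjecture gives a polynomial threshold for the averaged problems, and for hypersurfaces whose equation splits into two large parts. The conjecture only says that certain points are scarce, whereas our conclusions assert that points exist and count them asymptotically.

Our results fall short of a polynomial version of Birch's theorem in two ways. They do not cover a single equation which does not split. Also, \emph{Theorems \ref{thm:split}, \ref{thm:values}, \ref{thm:mean} and \ref{thm:app} are conditional}. Theorem \ref{thm:tangent} is unconditional. A recently announced result on Vojta's conjecture is mentioned in \cite[Remark 1.1]{CXY}. We have not seen that work, and we treat the conjecture as a hypothesis.

\subsection{}
We need only the following case of \cite[Conjecture 3.4.3]{Voj}. Here $h$ denotes a logarithmic height and $m_\infty(D,\cdot)$ a local height for $D$ at the real place.

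\begin{conjV}
Let $V$ be a smooth projective geometrically integral variety over $\QQ$, let $D$ be a reduced normal crossings divisor on $V$, let $L$ be ample, and let $\varepsilon>0$. Then
\[
m_\infty(D,P)+h_{K_V}(P)\leq\varepsilon h_L(P)+O(1)
\]
for all $P\in V(\QQ)$ outside a proper Zariski closed subset.
\end{conjV}

Throughout, $d\geq3$ and
\[
n_0=\tfrac12d(d+1)^3,\qquad \Delta=\tfrac12d(d+1).
\]
Forms have integer coefficients, and a form is \emph{nonsingular} if its gradient has no nonzero complex zero. We write $|x|$ for the maximum norm, $\|y\|$ for the distance from $y$ to $\ZZ$, and $e(y)=e^{2\pi iy}$. We always take $B\geq2$. Implied constants may depend on the forms, on $\varepsilon$, and on the weight $w$ and the vector $v$ introduced below.

For a nonsingular form $F$ of degree $d$ in $n$ variables and $w\in C_c^\infty(\RR^n)$, put
\[
r(m)=\sum_{x\in\ZZ^n,\ F(x)=m}w(x/B).
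\]
For $\gcd(a,q)=1$ and $\beta\in\RR$ let
\[
A(q,a)=q^{-n}\sum_{x\bmod q}e\Big(\frac{aF(x)}q\Big),\qquad
I(\beta)=\int_{\RR^n}w(x)e(\beta F(x))\,dx.
\]
The Hardy--Littlewood prediction for $r(m)$ is $\rho(m)=\fS(m)\fJ(m/B^d)B^{n-d}$, where
\[
\fS(m)=\sum_{q\geq1}\ \sum_{a\in(\ZZ/q)^\times}A(q,a)e\Big(-\frac{am}q\Big),\qquad
\fJ(y)=\int_\RR I(\beta)e(-\beta y)\,d\beta.
\]
Both converge absolutely for $n\geq12d$, by Lemma \ref{lem:local}.

\begin{maintheorem}[Split hypersurfaces]\label{thm:split}
Assume Vojta's conjecture. Let $F(x)$ and $G(y)$ be nonsingular forms of degree $d$ in disjoint sets of at least $n_0$ variables each, and let $n$ be the total number of variables. For the form $F+G$ and a weight $w=w_1(x)w_2(y)$ one has, uniformly in $m\in\ZZ$,
\[
r(m)=\rho(m)+O(B^{n-d-1+\varepsilon}).
\]
The hypersurface $X\subseteq\PP^{n-1}$ given by $F+G=0$ satisfies
\[
N(X,B)=(c_X+o(1))B^{n-d},
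\]
with $c_X>0$ if $X$ has points over $\RR$ and every $\QQ_p$. In particular, $X$ satisfies the Hasse principle.
\end{maintheorem}

On average over $m$, no splitting is needed.

\begin{maintheorem}[Values of an arbitrary form]\label{thm:values}
Assume Vojta's conjecture. For every nonsingular form of degree $d$ in $n\geq n_0$ variables,
\[
\sum_{m\in\ZZ}|r(m)-\rho(m)|^2\ll B^{2n-d-1+\varepsilon}.
\]
\end{maintheorem}

For comparison, $\sum_m|\rho(m)|^2$ has order $B^{2n-d}$ when $w\neq0$.

\subsection{Mean values and tangent vectors}
Both theorems rest on a mean value estimate. For $v\in\ZZ^n$ expand
\begin{equation}\label{eq:polar}
F(x+tv)=\sum_{k=0}^dF_k(x)t^{d-k},
\end{equation}
so that $F_k$ is a form of degree $k$ and $F_d=F$. Call $v$ \emph{admissible} if $F_1\neq0$ and $F_2,\ldots,F_d$ are nonsingular. Every nonsingular $F$ has admissible vectors (Lemma \ref{lem:admissible}). Define
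\begin{align*}
J(B)&=\#\{x,y\in\ZZ^n: |x|,|y|\leq B,\ F_k(x)=F_k(y)\text{ for }1\leq k\leq d\},\\
T(B)&=\#\{x,u\in\ZZ^n: |x|,|u|\leq B,\ \nabla F_k(x)\cdot u=0\text{ for }1\leq k\leq d\}.
\end{align*}

\begin{maintheorem}[Mean value theorem]\label{thm:mean}
Assume Vojta's conjecture. If $F$ is nonsingular of degree $d$ in $n\geq n_0$ variables and $v$ is admissible, then $J(B)\ll B^{2n-\Delta+\varepsilon}$.
\end{maintheorem}

For $F=x_1^d+\cdots+x_n^d$ and $v=(1,\ldots,1)$ this is Vinogradov's mean value theorem, known unconditionally for $n\geq\Delta$ \cite{BDG,Woo19}. Those proofs use the separation of variables. We instead compare $J(B)$ with its linearization $T(B)$.

\begin{maintheorem}[Tangent vectors]\label{thm:tangent}
If $F$ is nonsingular of degree $d$ in $n\geq n_0$ variables and $v$ is admissible, then, unconditionally, $T(B)\ll B^{2n-\Delta}$.
\end{maintheorem}

Bihomogeneous counts of this kind were treated by Schindler \cite{Sch}, and tangent vectors to hypersurfaces by Browning and Sawin \cite{BS}. Both use Weyl differencing and need exponentially many variables. Our proof uses no differencing.

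\subsection{An application}
Let $\Lambda$ be the von Mangoldt function, extended by zero to $m\leq0$.

\begin{maintheorem}\label{thm:app}
Assume Vojta's conjecture, and let $F$ be nonsingular of degree $d$ in $n\geq n_0$ variables.
\begin{enumerate}
\item The integers represented by $F$ over $\RR$ and every $\ZZ_p$, but not over $\ZZ$, have density zero.
\item Let $\nu_p$ be the proportion of $x\in(\ZZ/p)^n$ with $F(x)=0$. Then
\[
\lim_{B\to\infty}B^{-n}\sum_{x\in\ZZ^n}w(x/B)\Lambda(F(x))
=\prod_p\frac{1-\nu_p}{1-1/p}\int_{F>0}w(x)\,dx.
\]
\end{enumerate}
\end{maintheorem}

Part (2) is the Bateman--Horn conjecture for $F$. It is proved unconditionally in \cite{DS} for $n>(d-1)2^{d-1}$.

\subsection{Lower bounds and a question}
Section \ref{sec:lower} shows that the exponents of $B$ in Theorems \ref{thm:mean} and \ref{thm:tangent} are optimal, and that both theorems fail for $n<\Delta$. So the threshold in these theorems must grow at least quadratically in $d$. We do not know whether Vojta's conjecture implies the Hasse principle for \emph{every} smooth hypersurface in polynomially many variables.

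\subsection{Structure of the paper}
Section \ref{sec:det} develops the determinant method of Bombieri and Pila \cite{BoPi} for polynomials which are simultaneously close to integers. Section \ref{sec:tangent} deduces Theorem \ref{thm:tangent}. Section \ref{sec:proofs} proves the other theorems, subject to one proposition. There we pass from $J(B)$ to the minor arcs by adapting an argument of Wooley \cite{Woo12}. Section \ref{sec:vojta} derives the remaining proposition from Vojta's conjecture. The idea of applying such a conjecture to fibre powers is due to Caporaso, Harris and Mazur \cite{CHM}, and McKinnon \cite{McK} used Vojta's conjecture to bound the number of points of bounded height. Section \ref{sec:lower} contains the lower bounds.

\section{The determinant method modulo one}\label{sec:det}

Fix forms $G_1,\ldots,G_n\in\ZZ[x_1,\ldots,x_n]$ of degree $h\geq1$ with no common zero in $\CC^n\setminus\{0\}$. We consider tuples $g=(g_1,\ldots,g_n)$ of the shape
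\[
g_i=\alpha G_i+\ell_i,\qquad\alpha\in\RR,\quad\ell_i\in\RR[x],\quad\deg\ell_i<h,
\]
and write
\[
N(g;B,\delta)=\#\{x\in\ZZ^n:|x|\leq B,\ \|g_i(x)\|\leq\delta\text{ for all }i\}.
\]
Constants in this section depend only on the $G_i$. They do not depend on $\alpha$ or on the $\ell_i$.

The first lemma is related to Coppersmith's theorem on small roots of a congruence \cite{Cop}. It allows several variables and arbitrary real terms of lower degree.

\begin{lem}\label{lem:det}
There is a constant $C$ with the following property. Let $U\geq2$ and $\delta>0$, and suppose that $a,q$ are coprime integers with
\[
U^{h+1}\leq q\leq(\delta U)^{-1},\qquad|q\alpha-a|\leq U^{-h-1}.
\]
Then $N(g;U,\delta)\leq C$.
\end{lem}

\begin{proof}
Let $S$ be a set of $s$ of the points counted. For $x\in S$ let $m_i(x)$ be an integer nearest to $g_i(x)$. Choose integers $a',q'$ with $aa'+qq'=1$, and define integer-valued functions on $S$ by
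\[
Y_i=qm_i-aG_i,\qquad Z_i=a'm_i+q'G_i.
\]
Then
\begin{equation}\label{eq:G}
G_i=qZ_i-a'Y_i.
\end{equation}
The hypotheses show that the real-valued functions
\[
\widetilde Y_i=Y_i-q\ell_i=q(m_i-g_i)+(q\alpha-a)G_i,\qquad
\widetilde Z_i=Z_i-\frac{a'}qY_i=\frac{G_i}q
\]
are $O(1/U)$ on $S$. The lemma is trivial for bounded $U$, so we may assume that they are at most $U^{-1/2}$ in absolute value.

Give $x_i$, $Y_i$, $Z_i$ the weights $2$, $2h-1$, $2h$, respectively. Let $W_t\subseteq\RR^S$ be the span of the monomials $x^AY^bZ^c$ of weight at most $t$. Polynomials in $x$ separate the points of $S$, so $W_t=\RR^S$ for large $t$.

By the Nullstellensatz there is $c_0$ such that every monomial in $x$ of degree greater than $c_0$ lies in the ideal $(G_1,\ldots,G_n)$. By induction on the degree, every monomial in $x$ is therefore a linear combination of products $x^AG^c$ of the same degree with $\deg x^A\leq c_0$. Call $x^AY^bZ^c$ \emph{reduced} if $\deg x^A\leq c_0$. By \eqref{eq:G}, the reduced monomials of weight at most $t$ span $W_t$.

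Choose a basis $\varphi_1,\ldots,\varphi_s$ of $\RR^S$ consisting of reduced monomials, such that for every $t$ those of weight at most $t$ span $W_t$. Then $\det(\varphi_j(x))_{j\leq s,\,x\in S}$ is a nonzero integer.

Let $\widetilde\varphi_j$ be obtained from $\varphi_j$ by replacing $Y,Z$ with $\widetilde Y,\widetilde Z$. The terms of $\ell_i$ have smaller weight than $Y_i$, and $Y_i$ has smaller weight than $Z_i$. So if $\varphi_j$ has weight $t$, then $\widetilde\varphi_j-\varphi_j\in W_{t-1}$. The replacement is thus unitriangular and preserves the determinant. If $k_j$ is the total degree of $\varphi_j$ in $Y$ and $Z$, we obtain
\[
1\leq|\det(\widetilde\varphi_j(x))|\leq s!\,U^{\sum_j(c_0-k_j/2)}.
\]
Only finitely many reduced monomials have a given degree in $Y$ and $Z$. Hence there is $s_0$, depending only on $n$ and $c_0$, such that the exponent is at most $-1$ when $s=s_0$. It follows that $N(g;U,\delta)<s_0$ or $U\leq s_0!$. Either alternative bounds $N(g;U,\delta)$.
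\end{proof}

\begin{cor}\label{cor:small}
Let $U\geq2$ and $0<\delta\leq U^{-h-2}$. If $N(g;U,\delta)>C$, then there is an integer $1\leq q<U^{h+1}$ with $\|q\alpha\|\leq\delta U$.
\end{cor}

\begin{proof}
Dirichlet's theorem gives coprime $a,q$ with $1\leq q\leq(\delta U)^{-1}$ and $|q\alpha-a|\leq\delta U\leq U^{-h-1}$. By Lemma \ref{lem:det}, $q<U^{h+1}$.
\end{proof}

The next statement replaces Davenport's shrinking lemma in Birch's argument. Unlike that lemma, it does not require the polynomials to be linear.

\begin{prop}\label{prop:shrink}
There is a constant $C'$ such that the following holds for $B\geq U\geq2$ and $0<\delta\leq(2U)^{-h-2}$. If $N(g;B,\delta)>C'(B/U)^n$, then there is an integer $q$ with
\[
1\leq q<U^{h+1},\qquad\|q\alpha\|\leq2^h\delta U^{2h+2}B^{-h}.
\]
\end{prop}

\begin{proof}
Let $l$ be maximal with $2^l\leq B/U$. For $0\leq j\leq l$, the integer points with $|x|\leq B$ can be covered by $O((B/U)^n)$ sets $\{x_0+2^ju:u\in\ZZ^n,\ |u|\leq U\}$. If $C'$ is large, one of these sets contains more than $C$ of the points counted. The part of degree $h$ of $g_i(x_0+2^ju)$ is $2^{jh}\alpha G_i(u)$. Corollary \ref{cor:small} therefore gives integers $a_j,q_j$ with
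\[
1\leq q_j<U^{h+1},\qquad|q_j2^{jh}\alpha-a_j|\leq\delta U.
\]
For $j<l$ it follows that
\[
|a_{j+1}q_j-2^ha_jq_{j+1}|\leq(1+2^h)\delta U^{h+2}<1.
\]
So the fraction $a_j/(q_j2^{jh})$ does not depend on $j$, and
\[
|q_0\alpha-a_0|=\frac{q_0}{q_l2^{lh}}\,|q_l2^{lh}\alpha-a_l|\leq U^{h+1}(2U/B)^h\delta U.\qedhere
\]
\end{proof}

\section{Counting tangent vectors}\label{sec:tangent}

In this section $F$ is a nonsingular form of degree $d$ in $n\geq2$ variables.

\subsection{Admissible vectors}

\begin{lem}\label{lem:admissible}
There is an admissible $v\in\ZZ^n$.
\end{lem}

\begin{proof}
We have $F_1(x)=\nabla F(v)\cdot x$, which is nonzero for $v\neq0$. Let $2\leq k\leq d$. The $\partial_iF_k(x)$ are bihomogeneous in $(x,v)$, so they define a closed subset $W$ of $\PP^{n-1}\times\PP^{n-1}$. Differentiating \eqref{eq:polar} and setting $v=x$ gives $\partial_iF_k(x)=\binom{d-1}{k-1}\partial_iF(x)$. Hence $W$ misses the diagonal.

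If $\dim W\geq n-1$, the closed affine cone over $W$ in $\Aff^{2n}$ would have dimension at least $n+1$, and would meet the linear space $x=v$ outside the origin. This is impossible, so $\dim W\leq n-2$. It suffices to take $v$ outside the second projection of $W$ for each $k$.
\end{proof}

\subsection{The main estimate}
Fix an admissible $v$ and put $\kappa=(d+1)^2$. For $\alpha\in(\RR/\ZZ)^d$ let $E(\alpha)$ be the set of $x\in\ZZ^n$ with $|x|\leq B$ and
\[
\Big\|\sum_{k=1}^d\alpha_k\partial_iF_k(x)\Big\|\leq B^{-1}\qquad(1\leq i\leq n).
\]
Let $\fN(U)$ be the set of $\alpha$ for which there is an integer $q$ with
\[
1\leq q\leq U^\kappa,\qquad\|q\alpha_k\|\leq U^\kappa B^{-k}\qquad(1\leq k\leq d).
\]
These sets increase with $U$, and
\begin{equation}\label{eq:meas}
\meas\fN(U)\ll U^{\kappa(d+1)}B^{-\Delta}.
\end{equation}

\begin{prop}\label{prop:critical}
There is $U_0\geq2$, depending only on $F$ and $v$, such that for $U_0\leq U\leq B^{1/\kappa}$ and $\alpha\notin\fN(U)$ one has $\#E(\alpha)\ll(B/U)^n$.
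\end{prop}

\begin{proof}
Suppose that $\#E(\alpha)>C'(B/U)^n$, where $C'$ is the largest of the constants which Proposition \ref{prop:shrink} attaches to $\nabla F_2,\ldots,\nabla F_d$. We show that $\alpha\in\fN(U)$. Put
\[
\delta_k=B^{-1}U^{\kappa-(k+1)^2},
\]
so that $\delta_d=B^{-1}$ and $\delta_{k-1}=U^{2k+1}\delta_k$. By downward induction on $k$ we construct positive integers $Q_k$ with
\begin{equation}\label{eq:induct}
\Big\|Q_k\sum_{j\leq k}\alpha_j\partial_iF_j(x)\Big\|\leq\delta_k\qquad(x\in E(\alpha),\ 1\leq i\leq n).
\end{equation}
We start with $Q_d=1$.

Suppose \eqref{eq:induct} holds for some $k\geq2$. Since $U^\kappa\leq B$, we have $\delta_k\leq U^{-(k+1)^2}\leq(2U)^{-k-1}$. Proposition \ref{prop:shrink}, with $h=k-1$ and $G_i=\partial_iF_k$, gives $1\leq q_k<U^k$ such that $Q_{k-1}=q_kQ_k$ satisfies
\begin{equation}\label{eq:approx}
\|Q_{k-1}\alpha_k\|\leq2^{k-1}\delta_kU^{2k}B^{1-k}.
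\end{equation}
As $\partial_iF_k(x)$ is an integer of size $O(B^{k-1})$, we get $\|Q_{k-1}\alpha_k\partial_iF_k(x)\|\ll\delta_kU^{2k}$. Multiply \eqref{eq:induct} by $q_k$ and remove this term. The new bound is $q_k\delta_k+O(\delta_kU^{2k})$, which is at most $\delta_{k-1}$ if $U_0$ is large. This completes the induction.

For $k=1$, choose $i$ such that the integer $\partial_iF_1$ is nonzero, and let $q_1=|\partial_iF_1|$. We may assume $U_0\geq\max(q_1,2^d)$. Put $q=q_1Q_1=q_1\cdots q_d\leq U^\Delta\leq U^\kappa$. Then $\|q\alpha_1\|\leq\delta_1\leq U^\kappa B^{-1}$ by \eqref{eq:induct}. For $k\geq2$, \eqref{eq:approx} gives
\[
\|q\alpha_k\|\leq q_1\cdots q_{k-1}\,\delta_{k-1}B^{1-k}\leq U^{k(k-1)/2+\kappa-k^2}B^{-k}\leq U^\kappa B^{-k}.
\]
Thus $\alpha\in\fN(U)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tangent}}
Choose a Schwartz function $\psi\geq0$ on $\RR$ with $\psi\geq1$ on $[-1,1]$ and with $\widehat\psi$ supported in $[-1,1]$. By Poisson summation, $\sum_{u\in\ZZ}\psi(u/B)e(\theta u)$ is $O(B)$, and it vanishes unless $\|\theta\|\leq B^{-1}$. Orthogonality gives
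\begin{align*}
T(B)&\leq\sum_{|x|\leq B}\int_{(\RR/\ZZ)^d}\prod_{i=1}^n\Big(\sum_{u\in\ZZ}\psi(u/B)\,e\Big(u\sum_k\alpha_k\partial_iF_k(x)\Big)\Big)\,d\alpha\\
&\ll B^n\int_{(\RR/\ZZ)^d}\#E(\alpha)\,d\alpha.
\end{align*}
We may assume $B\geq U_0^\kappa$. Let $U_j=2^jU_0$, and let $l$ be maximal with $U_l\leq B^{1/\kappa}$. Split the integral into $\fN(U_0)$, the sets $\fN(U_{j+1})\setminus\fN(U_j)$ for $j<l$, and the complement of $\fN(U_l)$. By Proposition \ref{prop:critical} and \eqref{eq:meas},
\[
\int\#E(\alpha)\,d\alpha\ll B^n\Big(B^{-\Delta}+B^{-\Delta}\sum_{j<l}U_j^{\kappa(d+1)-n}+B^{-n/\kappa}\Big).
\]
Now $n\geq n_0=\kappa\Delta$, and $\Delta>d+1$ because $d\geq3$. So the right-hand side is $O(B^{n-\Delta})$.\qed

\section{Proofs of Theorems \ref{thm:split}, \ref{thm:values}, \ref{thm:mean}, \ref{thm:app}}\label{sec:proofs}

Let $F$ be nonsingular of degree $d$ in $n$ variables, and put
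\[
S(\alpha)=\sum_{x\in\ZZ^n}w(x/B)e(\alpha F(x))=\sum_mr(m)e(\alpha m).
\]
For $1\leq Q\leq B$ let $\fM\subseteq\RR/\ZZ$ be the set of $\alpha$ with $\|q\alpha\|\leq QB^{-d}$ for some integer $1\leq q\leq Q$. Let $\fm$ be its complement. The first two subsections are unconditional.

\subsection{The minor arcs}
As in Wooley's treatment of Waring's problem \cite{Woo12}, we gain by averaging over translations.

\begin{prop}\label{prop:minor}
For any $v\in\ZZ^n$ there is a constant $c\geq1$ such that
\[
\int_\fm|S(\alpha)|^2\,d\alpha\ll Q^{-1}B^{\Delta-d}J(cB).
\]
\end{prop}

\begin{proof}
Choose $c$ so that $w((x+tv)/B)\neq0$ and $1\leq t\leq B$ imply $|x|\leq cB$. For $\gamma\in(\RR/\ZZ)^{d-1}$ and $\xi\in\RR^n$ put
\[
R_\xi(\gamma,\alpha)=\sum_{|x|\leq cB}e\Big(\alpha F(x)+\sum_{k=1}^{d-1}\gamma_kF_k(x)+\frac{\xi\cdot x}B\Big).
\]
By orthogonality, $\iint|R_\xi(\gamma,\alpha)|^2\,d\gamma\,d\alpha\leq J(cB)$.

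For an integer $1\leq t\leq B$, replace $x$ by $x+tv$ in $S(\alpha)$, use \eqref{eq:polar}, and apply Fourier inversion to $w$. Cauchy--Schwarz then gives
\begin{equation}\label{eq:shift}
|S(\alpha)|^2\ll\int_{\RR^n}|\widehat w(\xi)|\,|R_\xi(\gamma_t,\alpha)|^2\,d\xi,\qquad
\gamma_t=(\alpha t^{d-1},\ldots,\alpha t^2,\alpha t).
\end{equation}

Let $\alpha\in\fm$. We claim that only $O(B/Q)$ integers $t$ satisfy $|t|\leq B$ and $\|\alpha t\|<B^{1-d}$. Let $t,t'$ be two of them, and let $a,a'$ be the integers nearest to $\alpha t,\alpha t'$. Then $|at'-a't|<2B^{2-d}\leq1$. So all the pairs $(t,a)$ are multiples $j(q,a_0)$ of one primitive pair with $q\geq1$. They satisfy $|j|q\leq B$ and $|j|\,|q\alpha-a_0|<B^{1-d}$. Since $q>Q$ or $|q\alpha-a_0|>QB^{-d}$, we get $|j|<B/Q$, proving the claim.

Hence the points $\alpha t$, $1\leq t\leq B$, can be split into $O(B/Q)$ sets, each $B^{1-d}$-separated modulo $1$. Write
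\[
R_\xi(\gamma,\alpha)=\sum_\mu e(\mu_1\gamma_1+\cdots+\mu_{d-2}\gamma_{d-2})P_\mu(\gamma_{d-1}).
\]
Here $\mu$ takes $O(B^{1+\cdots+(d-2)})$ values, and each $P_\mu$ is a trigonometric polynomial of degree $O(B^{d-1})$. Apply Cauchy--Schwarz in $\mu$, and then the large sieve inequality to each $P_\mu$ on each separated set. This gives
\[
\sum_{1\leq t\leq B}|R_\xi(\gamma_t,\alpha)|^2\ll\frac BQ\,B^{\Delta-d}\int|R_\xi(\gamma,\alpha)|^2\,d\gamma.
\]
To finish, average \eqref{eq:shift} over $t$ and integrate over $\alpha\in\fm$.
\end{proof}

\subsection{The major arcs}
This part is standard. We include it because the usual references assume exponentially many variables.

\begin{lem}\label{lem:local}
If $n\geq12d$, then $A(q,a)\ll q^{-4}$ and $I(\beta)\ll(1+|\beta|)^{-2}$.
\end{lem}

\begin{proof}
By the Chinese remainder theorem it suffices to prove $|A(p^k,a)|\leq C_pp^{-4k}$, with $C_p=1$ for almost all $p$. If $p\nmid d$ and $F$ is nonsingular modulo $p$, then $|A(p,a)|\leq(d-1)^np^{-n/2}$ by Deligne \cite[Th\'eor\`eme 8.4]{Del}. This settles $k=1$.

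Let $k\geq2$ and $l=\lfloor k/2\rfloor\geq k/3$. Averaging over translations of $x$ by $p^{k-l}\ZZ^n$ bounds $|A(p^k,a)|$ by the measure of $\{x\in\ZZ_p^n:p^l\mid\nabla F(x)\}$. On primitive vectors, the valuation of $\nabla F$ is bounded by a constant $c_p$, which is zero for almost all $p$. By homogeneity, the measure is at most $p^{-n(l-c_p)/(d-1)}\leq p^{nc_p}p^{-4k}$.

For $I(\beta)$ with $|\beta|\geq1$, use a smooth dyadic partition of unity. The region $|x|\ll|\beta|^{-1/(2d)}$ contributes $O(|\beta|^{-n/(2d)})$. On each remaining shell $|x|\asymp r$, rescaling gives the phase $\beta r^dF$. It has no critical point, and $|\beta|r^d\gg|\beta|^{1/2}$. Integration by parts therefore saves any power of $|\beta|$.
\end{proof}

In particular $\fJ$ is continuous. It is the density of the image of $w(x)\,dx$ under $F$, so it has compact support. Also $\fS(m)=\prod_p\sigma_p(m)$, where $\sigma_p$ is the density of the image under $F$ of Haar measure on $\ZZ_p^n$. Each $\sigma_p$ is continuous on $\ZZ_p$, and $\sigma_p=1+O(p^{-3})$ uniformly. Since $F$ is a submersion away from the origin, $\sigma_p(F(x))>0$ for all nonzero $x\in\ZZ_p^n$. Likewise, if $w\geq0$, then $\fJ(F(x))>0$ whenever $x\neq0$ and $w(x)>0$.

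\begin{prop}\label{prop:major}
Let $n\geq12d$, let $Q=B^{1-\eta}$ with $0<\eta<1$ fixed, and put $M(\alpha)=\sum_m\rho(m)e(\alpha m)$. For $s\in\{1,2\}$,
\[
\|S\mathbf 1_\fM-M\|_{L^s(\RR/\ZZ)}\ll_\eta B^{n-d/s}Q^{-1}.
\]
\end{prop}

\begin{proof}
Comparing Fourier coefficients, we find
\begin{equation}\label{eq:M}
M(\alpha)=\sum_{a/q\in\QQ}A(q,a)B^nI(B^d(\alpha-a/q)),
\end{equation}
with fractions in lowest terms. For large $B$, the set $\fM$ is the disjoint union of the arcs $\alpha=a/q+\beta$ with $q\leq Q$ and $|\beta|B^d\leq Q/q$.

On such an arc, apply Poisson summation to $S(\alpha)$ in residue classes modulo $q$. The zero frequency gives the term $a/q$ of \eqref{eq:M}. A frequency $z\in\ZZ^n\setminus\{0\}$ contributes at most
\[
B^n\Big|\int w(x)\,e(\beta B^dF(x)-Bz\cdot x/q)\,dx\Big|.
\]
Since $|\beta|B^d\leq B^{-\eta}B/q$ and $B/q\geq B^\eta$, integration by parts bounds the integral by $O_K((B^\eta|z|)^{-K})$ for every $K$. So these frequencies are negligible.

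It remains to bound the terms of \eqref{eq:M} with $q>Q$, and the terms with $q\leq Q$ outside their own arcs. By Lemma \ref{lem:local}, each class $a/q$ modulo $1$ contributes a function of $L^s$-norm $O(q^{-4}B^{n-d/s}\min(1,q/Q))$. There are at most $q$ classes with denominator $q$, and $\sum_qq^{-3}\min(1,q/Q)\ll Q^{-1}$.
\end{proof}

\subsection{Proofs of the main results}
Vojta's conjecture enters only through the following proposition, proved in Section \ref{sec:vojta}.

\begin{prop}\label{prop:collisions}
Assume Vojta's conjecture. Let $\Phi$ be a tuple of polynomials in $\ZZ[x_1,\ldots,x_n]$ with Jacobian matrix $\Phi'$, and put
\[
\tau(x)=\#\{u\in\ZZ^n:|u|\leq B,\ \Phi'(x)u=0\}.
\]
Then
\[
\#\{x,y\in\ZZ^n:|x|,|y|\leq B,\ \Phi(x)=\Phi(y)\}\ll_{\Phi,\varepsilon}B^\varepsilon\sum_{|x|\leq B}\tau(x).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Proposition \ref{prop:collisions} with $\Phi=(F_1,\ldots,F_d)$ gives $J(B)\ll B^\varepsilon T(B)$. Now apply Theorem \ref{thm:tangent}.
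\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
Take $Q=B^{1-\varepsilon/2}$ and an admissible $v$. Theorem \ref{thm:mean} and Proposition \ref{prop:minor} give
\begin{equation}\label{eq:L2}
\int_\fm|S(\alpha)|^2\,d\alpha\ll B^{2n-d-1+\varepsilon}.
\end{equation}
By Parseval's identity, the sum in the theorem equals $\|S-M\|_{L^2}^2$. Since $n_0\geq12d$, the result follows from \eqref{eq:L2} and Proposition \ref{prop:major} with $s=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The form $F+G$ is nonsingular, and its exponential sum factors as $S=S_FS_G$. Take $Q=B^{1-\varepsilon/2}$. Cauchy--Schwarz and \eqref{eq:L2}, applied to $F$ and to $G$, give $\int_\fm|S|\ll B^{n-d-1+\varepsilon}$. By Proposition \ref{prop:major} with $s=1$,
\[
|r(m)-\rho(m)|\leq\|S-M\|_{L^1}\ll B^{n-d-1+\varepsilon}.
\]

Let $N_0(B)$ count the integer zeros of $F+G$ of norm at most $B$. For $0<\theta<1$ choose a product weight $0\leq w\leq1$, supported in $[-1,1]^n$ and equal to $1$ on $[-\theta,\theta]^n$. Then $N_0(B)$ lies between the values of $r(0)$ at $B$ and at $B/\theta$. So the upper limit of $N_0(B)B^{d-n}$ is finite, and is at most $\theta^{d-n}$ times the lower limit. Letting $\theta\to1$ shows that $N_0(B)B^{d-n}$ has a limit $c$, with $c\geq\fS(0)\fJ(0)$. If $X$ is everywhere locally soluble, then $c>0$ by the remarks after Lemma \ref{lem:local}. M\"obius inversion gives the claim, with $c_X=c/(2\zeta(n-d))$.
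\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
(1) Choose $w\geq0$ positive on a ball whose image under $F$ contains $[-1,1]\cap F(\RR^n)$. Choose $p_0$ such that $\prod_{p>p_0}\sigma_p(m)\geq1/2$ for all $m$. For $c>0$ consider the compact sets
\[
\{y\in F(\ZZ_p^n):\sigma_p(y)\leq c\}\quad(p\leq p_0),\qquad
\{y\in[-1,1]\cap F(\RR^n):\fJ(y)\leq c\}.
\]
As $c\to0$, each decreases to a subset of $\{0\}$, so its measure tends to zero. Thus, given $\eta>0$, there is $c'>0$ with the following property for large $B$: all but $\eta B^d$ of the locally represented integers $|m|\leq B^d$ satisfy $\rho(m)\geq c'B^{n-d}$. By Theorem \ref{thm:values}, only $O_\eta(B^{d-1+\varepsilon})$ such integers have $r(m)=0$.

(2) Both $r(m)$ and $\rho(m)$ vanish unless $m\ll B^d$. By Cauchy--Schwarz and Theorem \ref{thm:values},
\[
\sum_mr(m)\Lambda(m)=\sum_m\rho(m)\Lambda(m)+O(B^{n-1/2+\varepsilon}).
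\]
For fixed $a/q$, the prime number theorem in progressions gives
\[
B^{-d}\sum_m\Lambda(m)\fJ(m/B^d)e(-am/q)\longrightarrow\frac{\mu(q)}{\varphi(q)}\int_0^\infty\fJ(y)\,dy,
\]
and the integral equals $\int_{F>0}w$. The left-hand side is bounded uniformly in $a/q$, so Lemma \ref{lem:local} allows us to sum over $a/q$. Finally, $\sum_{a\in(\ZZ/p)^\times}A(p,a)=p\nu_p-1$, whence
\[
\sum_q\frac{\mu(q)}{\varphi(q)}\sum_{a\in(\ZZ/q)^\times}A(q,a)
=\prod_p\Big(1-\frac{p\nu_p-1}{p-1}\Big)=\prod_p\frac{1-\nu_p}{1-1/p}.\qedhere
\]
\end{proof}

\section{Reduction to tangent vectors via Vojta's conjecture}\label{sec:vojta}

We assume Vojta's conjecture throughout this section and prove Proposition \ref{prop:collisions}. We use the standard theory of heights and adelic metrics \cite[Chapter 2]{BG}.

Let $P$ be a smooth integer point of a variety $Y\subseteq\Aff^N_\QQ$ of dimension $m$. Its \emph{tangent lattice} is $T_PY\cap\ZZ^N$. The Pl\"ucker coordinates $\pi_I(P)$ of this lattice, indexed by the subsets $I\subseteq\{1,\ldots,N\}$ of size $m$, are coprime integers. We first express the conjecture as a bound for them.

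\begin{lem}\label{lem:plucker}
Let $Y\subseteq\Aff^N_\QQ$ be a closed, geometrically integral subvariety of dimension $m\geq1$. For all $P\in Y\cap\ZZ^N$ outside a proper closed subset of $Y$, and all $I$,
\[
|\pi_I(P)|\ll_Y\max(1,|P|)\prod_{i\in I}\max(1,|P_i|).
\]
\end{lem}

\begin{proof}
Let $V$ be a resolution of the closure of $Y$ in $(\PP^1)^N$. We choose it to be an isomorphism over the smooth locus of $Y$, and such that the reduced preimage $D$ of $(\PP^1)^N\setminus\Aff^N$ has simple normal crossings. Each coordinate $x_i$ is a morphism $V\to\PP^1$. Let $E_i$ be its polar divisor, so that $D$ is the support of $\sum_iE_i$.

Away from $E_i$ the form $dx_i$ is regular. Near a point of $E_i$, the function $1/x_i$ is a unit times a monomial in local equations for $D$, so $dx_i/x_i$ has logarithmic poles. Hence $\omega_I=\bigwedge_{i\in I}dx_i$ is a global section of $K_V+D+\sum_{i\in I}E_i$. Fix an adelic metric on $K_V+D$. For $P\in V(\QQ)\setminus D$ and each place $p\leq\infty$ we then have
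\begin{equation}\label{eq:metric}
\|\omega_I(P)\|_p\leq c_p\prod_{i\in I}\max(1,|x_i(P)|_p),
\end{equation}
with constants $c_p$ which equal $1$ for almost all $p$.

Let $P$ be a smooth integer point of $Y$. Let $\omega\in\bigwedge^mT_P^*Y$ take the value $1$ on a basis of the tangent lattice, so that $\omega_I(P)=\pm\pi_I(P)\,\omega$. The $\pi_I(P)$ are coprime, so \eqref{eq:metric} gives $\|\omega\|_p\leq c_p$ for finite $p$. Using \eqref{eq:metric} at the real place as well, we get, whenever $\pi_I(P)\neq0$,
\[
h_{K_V+D}(P)=-\sum_{p\leq\infty}\log\|\omega\|_p\geq\log\frac{|\pi_I(P)|}{\prod_{i\in I}\max(1,|P_i|)}-O(1).
\]
Since $P$ is integral and $0\leq D\leq\sum_iE_i$, we have $h_D(P)=m_\infty(D,P)+O(1)$. Fix an ample $L$ on $V$. Then $h_L(P)\ll1+\log\max(1,|P|)$, because the smooth locus of $Y$ maps to $V$ by a morphism. Vojta's conjecture, with $\varepsilon$ small enough, now gives
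\[
h_{K_V+D}(P)\leq\log\max(1,|P|)+O(1)
\]
outside a proper closed subset. The lemma follows.
\end{proof}

Next we apply this to fibre powers, in the manner of \cite{CHM}.

\begin{lem}\label{lem:rigid}
Let $\Psi(b,z)$ be a tuple of integer polynomials in $b=(b_1,\ldots,b_a)$ and $z=(z_1,\ldots,z_N)$, and let $K\geq1$ and $\delta>0$. There is $C=C(\Psi,K,\delta)$ with the following property. Let $B\geq2$, let $b\in\ZZ^a$ with $|b|\leq B^K$, and let $B_1,\ldots,B_N\in[1,B^K]$. Then at most $C$ points $z\in\ZZ^N$ satisfy both of these conditions:
\begin{enumerate}
\item $\Psi(b,z)=0$, and $|z_i|\leq B_i$ for all $i$;
\item there is no nonzero $u\in\ZZ^N$ with $\partial_z\Psi(b,z)u=0$ and $|u_i|\leq B^\delta B_i$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there is a sequence of data $(B,b,B_1,\ldots,B_N)$, indexed by $\nu$, for which the sets $S_\nu$ of such points have size tending to infinity. Necessarily $B\to\infty$. Fix a nonprincipal ultrafilter on the indices; ``almost all $\nu$'' refers to it. Let $\QQ^*$ be the ultrapower of $\QQ$, let $b^*$ be the class of the parameters $b$, and let $S^*\subseteq(\QQ^*)^N$ be the ultraproduct of the $S_\nu$.

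The set $S^*$ is uncountable, while a finitely generated field has countable algebraic closure. So we can choose $z^{(1)},z^{(2)},\ldots\in S^*$ such that $z^{(j)}$ is not algebraic over $\QQ(b^*,z^{(1)},\ldots,z^{(j-1)})$. Let $Y_j\subseteq\Aff^{a+jN}_\QQ$ be the Zariski closure over $\QQ$ of the point $(b^*,z^{(1)},\ldots,z^{(j)})$. It is geometrically integral, because $\QQ$ is algebraically closed in $\QQ^*$. The projection $Y_j\to Y_{j-1}$ is dominant, of relative dimension at least $1$.

Fix $k$ with $k\delta>K(a+1)$. Choose representing sequences for the $z^{(j)}$. For each $\nu$ they give integer points $P_j\in\ZZ^{a+jN}$, $0\leq j\leq k$. For almost all $\nu$, the point $P_j$ lies in any prescribed dense open subset of $Y_j$. By generic smoothness we may thus assume that each $P_j$ is a smooth point of $Y_j$, and that each map $T_{P_j}Y_j\to T_{P_{j-1}}Y_{j-1}$ is surjective. We may also assume that Lemma \ref{lem:plucker} applies to $P_k\in Y_k$.

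Give $\RR^{a+jN}$ the Euclidean norm obtained after dividing the coordinates of $b$ by $B^K$ and the $i$-th coordinate of each block $z$ by $B_i$. Let $\Gamma_j$ be the tangent lattice of $Y_j$ at $P_j$, and let $\det\Gamma_j$ be its covolume for this norm. Then
\begin{equation}\label{eq:covol}
\det\Gamma_0\geq B^{-Ka},\qquad\det\Gamma_k\ll B^K.
\end{equation}
The first bound holds because $\Gamma_0\subseteq\ZZ^a$, and the second is Lemma \ref{lem:plucker}. Implied constants do not depend on $\nu$.

The projection is orthogonal for these norms, and it maps $\Gamma_j$ onto a sublattice of finite index in $\Gamma_{j-1}$. Its kernel on $\Gamma_j$ has positive rank. Since $\Psi$, applied to $b$ and the last block, vanishes on $Y_j$, this kernel consists of vectors $(0,\ldots,0,u)$ with $\partial_z\Psi(b,z)u=0$, where $z\in S_\nu$ is the last block of $P_j$. By (2), its nonzero vectors have norm greater than $B^\delta$. By Minkowski's theorem it has covolume $\gg B^\delta$. Therefore $\det\Gamma_j\gg B^\delta\det\Gamma_{j-1}$, and so $\det\Gamma_k\gg B^{k\delta-Ka}$. This contradicts \eqref{eq:covol} as $B\to\infty$.
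\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:collisions}]
Let $1\leq\tau_0\leq2(2B+1)^n$, let $c$ be a value of $\Phi$ on the box, and put
\[
S=\{x\in\ZZ^n:|x|\leq B,\ \Phi(x)=c,\ \tau(x)\leq\tau_0\}.
\]
We claim that $\#S\ll B^\varepsilon\tau_0$, uniformly in $c$ and $\tau_0$. The idea is to remove all short tangent vectors by imposing one congruence.

Put $\delta=\varepsilon/n$. For $x\in S$ let $U_x$ be the set of $u\in\ZZ^n$ with $\Phi'(x)u=0$ and $|u|\leq B^{1+\delta}$. A cube of side $B$ contains at most $\tau(x)$ elements of $U_x$, since their differences are counted by $\tau(x)$. So $\#U_x\leq L$, where $L=C_nB^\varepsilon\tau_0$ and $C_n\geq1$ depends only on $n$. Choose a prime $p$ with $2L\leq p\leq4L$.

No nonzero $u\in U_x$ is divisible by $p$. Indeed, $U_x$ would then contain the $p+1$ vectors $ju/p$ with $0\leq j\leq p$. Hence a random $\lambda\in\{0,\ldots,p-1\}^n$ satisfies
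\begin{equation}\label{eq:good}
\lambda\cdot u\not\equiv0\pmod p\qquad\text{for all }u\in U_x\setminus\{0\}
\end{equation}
with probability at least $1-L/p\geq1/2$. So there are $\lambda$ and $0\leq\lambda_0<p$ such that at least $\#S/(2p)$ points $x\in S$ satisfy both \eqref{eq:good} and $\lambda\cdot x\equiv\lambda_0\pmod p$.

Each such $x$ gives an integer solution $z=(x,x')$, with $|x'|\leq(n+1)B$, of
\[
\Phi(x)-c=0,\qquad\lambda\cdot x-\lambda_0-px'=0.
\]
This is a fixed polynomial system, with parameters $b=(c,\lambda,\lambda_0,p)$ of size $B^{O(1)}$. Let $(u,u')$ be an integer solution of the linearized system with $|u|\leq B^{1+\delta}$. Then $u\in U_x$ and $\lambda\cdot u=pu'$. By \eqref{eq:good}, $u=0$, and so $u'=0$. Lemma \ref{lem:rigid} now gives $\#S/(2p)\ll1$, which proves the claim.

Divide the points $|x|\leq B$ into $O(\log B)$ classes according to $2^l\leq\tau(x)<2^{l+1}$. Let $N_l(c)$ count the points of class $l$ with $\Phi(x)=c$. By Cauchy--Schwarz and the claim,
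\[
\sum_c\Big(\sum_lN_l(c)\Big)^2\ll\log B\sum_{l,c}N_l(c)^2\ll B^\varepsilon\log B\sum_{l,c}2^lN_l(c)\ll B^{2\varepsilon}\sum_{|x|\leq B}\tau(x).\qedhere
\]
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{prop}
For every form $F$ of degree $d$ in $n$ variables and every $v\in\ZZ^n$, both $J(B)$ and $T(B)$ are $\gg B^n+B^{2n-\Delta}$.
\end{prop}

\begin{proof}
The solutions with $x=y$, respectively $u=0$, give the term $B^n$. The map $(F_1,\ldots,F_d)$ takes $O(B^\Delta)$ values on the box, so Cauchy--Schwarz gives $J(B)\gg B^{2n-\Delta}$. For fixed $|x|\leq B$, the linear map $u\mapsto(\nabla F_k(x)\cdot u)_k$ takes $O(B^\Delta)$ values on $|u|\leq B/2$. Differences within a largest fibre give $\gg B^{n-\Delta}$ vectors $|u|\leq B$ in its kernel.
\end{proof}

Thus the exponent $2n-\Delta$ in Theorems \ref{thm:mean} and \ref{thm:tangent} is optimal, and neither theorem holds for $n<\Delta$. The least threshold on $n$ for Theorem \ref{thm:tangent} therefore lies between $d(d+1)/2$ and $d(d+1)^3/2$.

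The threshold in Theorem \ref{thm:split} must also grow with $d$. If $F$ has $n_1<d$ variables and $G=-F$, then the linear space $x=y$ contributes $\gg B^{n_1}$ points, which exceeds the predicted order $B^{2n_1-d}$.

\end{document}
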